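# Time-periodic solutions of nonlinear wave equations on arbitrary surfaces and planar domains, with or without damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the semilinear wave equation on an arbitrary compact surface or planar domain of finite area, with an arbitrary bounded nonnegative damping, possibly zero. We prove that every small smooth periodic forcing has a periodic response, except for a set of frequencies of small measure. We also prove a Lyapunov centre theorem for the undamped Klein–Gordon equation on every such domain, for almost every mass. No geometric control, decay rate, symmetry or separation of eigenvalues is assumed.

## 1. Introduction

Does the equation

$$u_{tt}-\Delta u+mu+a(x)u_t=F(\omega t,x,u),\qquad a\ge0,$$

with $F$ $2\pi$-periodic in its first variable, have a solution of period $2\pi/\omega$?

### Previous results

**Weak damping.** Galdi, Mohebbi, Zakerzadeh and Zunino [9] related the linear problem to the stability of the free evolution. Laurent and Rivas [12] and Galdi, Muha and Webster [10] showed that polynomial decay gives periodic solutions with a finite loss of derivatives. Muha, Schwarzacher and Webster [13] proved a converse: without polynomial decay, smooth resonant forcings exist for a dense $G_\delta$ set of periods.

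The nonlinear theorem of [12] holds for all periods, but it requires the nonlinearity to regain the lost derivatives. It is applied there to a planar domain with two convex obstacles. For a general geometry the decay is only logarithmic, and this method does not apply.

**No damping.** For $a=0$ the problem has small divisors. Periodic solutions for large sets of frequencies are known in the following settings:

- in dimension one (Craig–Wayne [8]);
- on tori (Bourgain [7], Berti–Bolle [3]);
- on Zoll manifolds (Berti–Bolle–Procesi [4]);
- on compact Lie groups and homogeneous spaces (Berti–Procesi [6], Berti–Corsi–Procesi [5]).

These proofs use special structure of the spectrum to separate the small divisors. The introduction of [5] mentions "the very hard problem of finding quasi-periodic solutions for NLW and NLS on any compact Riemannian manifold, if ever true", and adds: "This is an open problem also for periodic solutions."

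In general geometries, Baldi [1] treated the forced Kirchhoff equation, whose nonlinearity has a special nonlocal structure. Almost global existence is also known [2], but it does not produce periodic orbits.

### New results

We solve the periodic problem for wave equations in dimension two, in every geometry and with every bounded damping.

Let $X$ be a finite measure space and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $A\ge0$ be a self-adjoint operator on $L^2(X)$ with compact resolvent and eigenvalues $\mu_1\le\mu_2\le\cdots$. Let $B\ge0$ be a bounded operator. Both are assumed to commute with complex conjugation. Give $Y=D(A)$ the graph norm. Our hypothesis is

$$\#\{i:\mu_i\le E\}\le C(1+E)\quad(E\ge0),\qquad Y\hookrightarrow L^\infty(X).\tag{H}$$

It holds in the following cases, in each of which $B$ may be multiplication by any $0\le a\in L^\infty$.

1. $A=-\Delta$ with Dirichlet conditions on **any open set $\Omega\subset\mathbb R^2$ of finite area**. Domination by the free heat kernel gives $\operatorname{Tr}e^{-tA}\le|\Omega|/(4\pi t)$ and $\|e^{-tA}\|_{L^2\to L^\infty}\le Ct^{-1/2}$. These imply (H) and $\mu_1>0$.
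2. $A=-\Delta+m$, $m\ge0$, on **any compact Riemannian surface**, closed or with Dirichlet or Neumann conditions on a smooth boundary. Here (H) follows from Weyl's law and $H^2\subset L^\infty$.
3. $A=\Delta^2$, clamped or hinged, on any smooth bounded domain of dimension at most four, for the same reasons.

Let $F:\mathbb T\times X\times[-1,1]\to\mathbb R$ be measurable in $x$ and $C^l$ in $(t,y)$. We write $[F]_l$ for the supremum of the absolute values of its $(t,y)$-derivatives of order at most $l$.

**Theorem 1 (forced vibrations).** *There are absolute constants $r\in\mathbb N$ and $\kappa>0$ with the following property. Assume (H) and $\mu_1>0$, and let $I\subset(0,\infty)$ be a compact interval. There is $\varepsilon_0>0$ such that, whenever $[F]_r\le\varepsilon\le\varepsilon_0$, there is a Borel set $G\subset I$ with $|I\setminus G|\le\varepsilon^\kappa$ such that for every $\omega\in G$ the equation*

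$$u_{tt}+Bu_t+Au=F(\omega t,x,u)\tag{1}$$

*has a real solution $u(t)=z(\omega t)$ with $\|z\|_{C^2(\mathbb T;Y)}\le\varepsilon^{3/4}$. If $[F]_l<\infty$ for all $l$, then $z\in C^\infty(\mathbb T;Y)$.*

This covers the right-hand side $f(\omega t,x)+g(u)$ considered in [12], for any smooth $g$ with $g(0)=g'(0)=0$. Indeed, if $[f]_r\le\varepsilon^2$, the substitution $u=\varepsilon y$ gives (1) with $[F]_r\le C\varepsilon$.

**Theorem 2 (free vibrations).** *Assume (H). Let $\mu$ be a simple eigenvalue of $A$, with real normalized eigenfunction $\phi$. Let $g(x,y)$ satisfy $[g]_l<\infty$ for all $l$ and $g(x,0)=\partial_yg(x,0)=0$. For almost every $m>0$ there is a set $\mathcal E_m\subset(0,1)$ with*

$$\lim_{\rho\to0}\rho^{-1}|\mathcal E_m\cap(0,\rho)|=1$$

*such that, for every $\varepsilon\in\mathcal E_m$, the equation*

$$u_{tt}+Au+mu=g(x,u)\tag{2}$$

*has a real solution $u(t)=\varepsilon v(\omega t)$, where $v\in C^\infty(\mathbb T;Y)$ and*

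$$\|v-\phi\cos t\|_{C^2(\mathbb T;Y)}+|\omega^2-\mu-m|\le\varepsilon^{1/2}.$$

The first eigenvalue of the Laplacian is simple on a connected domain or surface, so Theorem 2 applies to all of them.

Frequencies must be excluded in Theorem 1, even when the damping is nonzero (Section 6). We make no claim about stability, or about wave equations in general geometries of dimension three or more.

### The idea

Newton's method with Fourier truncation, and polynomial bounds on truncated inverses obtained by varying eigenvalues, are classical [3, 7, 8]. That trapping costs only a polynomial at most frequencies is also the theme of [11]. The missing ingredient in a general geometry is a proof that the linearized equation does not carry low time frequencies to much higher ones.

The mode $e^{ikt}$ resonates with spatial quasimodes of frequency $\omega k$. For $k\sim N$ and $n\ne0$, the two numbers $\omega k$ and $\omega(k-n)$ behave like independent parameters down to the scale $1/N$. A Hilbert–Schmidt estimate then shows that a bounded potential rarely couples the corresponding quasimodes.

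Consequently, for most $\omega$, the interval $(N,2N]$ contains a window through which almost nothing is transmitted. One such window per scale suffices for Newton's method. No information about individual eigenfunctions is needed.

## 2. Notation and two lemmas

Write $I=[\omega_-,\omega_+]$, and give $\mathbb T$ its normalized measure. The symbol $\|\cdot\|$ denotes $L^2$ norms and the associated operator norms. Put

$$|v|_l=\max_{i\le l}\|\partial_t^iv\|_{L^\infty(\mathbb T\times X)},\qquad \|v\|_l=\|v\|_{C^l(\mathbb T;Y)}.$$

By (H), $|v|_l\le C\|v\|_l$.

For $v=\sum v_ke^{ikt}$ and $J\subset\mathbb Z$, let $P_Jv=\sum_{k\in J}v_ke^{ikt}$. For real $N>0$, let $P_N$ be the projection onto $|k|\le N$, and let $\mathcal P_N$ be the space of $Y$-valued trigonometric polynomials of degree at most $N$. Since $\|V_n\|_{L^\infty}\le|V|_l|n|^{-l}$, we have

$$|(1-P_b)V|_0\le2|V|_l\,b^{1-l}\qquad(b\in\mathbb N,\ l\ge2).\tag{3}$$

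Every operator that we invert is a bounded perturbation of a self-adjoint operator with compact resolvent. Such an operator has Fredholm index zero, so a lower bound implies invertibility.

The first lemma is a standard comparison between damped and undamped operators.

**Lemma 3.** *Let $H$ be self-adjoint, with no spectrum in $(-\zeta,\zeta)$, where $0<\zeta\le1$. Let $\Gamma$ be bounded, with $\Gamma\ge0$ or $\Gamma\le0$. Then*

$$\|(H+i\Gamma)\xi\|\ge\frac{\zeta^2}{4(1+\|\Gamma\|)}\|\xi\|.$$

*Proof.* Let $\|\xi\|=1$ and $\theta=\|(H+i\Gamma)\xi\|$. Taking the imaginary part of $\langle(H+i\Gamma)\xi,\xi\rangle$ gives $|\langle\Gamma\xi,\xi\rangle|\le\theta$. Hence $\|\Gamma\xi\|^2\le\|\Gamma\|\theta$, and $\zeta\le\|H\xi\|\le\theta+(\|\Gamma\|\theta)^{1/2}$. One of the last two terms is at least $\zeta/2$. ∎

The second lemma says that damped quasimodes are almost orthogonal. Fix a real function $U_0$ on $X$ with $\|U_0\|_{L^\infty}\le C_0$. For $\lambda\in\mathbb R$ put

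$$p(\lambda)=A+U_0-\lambda^2+i\lambda B,\qquad\text{so that}\quad p(\lambda)^*=p(-\lambda).$$

Let $\Pi_w(\lambda)$ be the spectral projection of $p(\lambda)^*p(\lambda)$ onto $[0,w^2]$. It has finite rank, and

$$\|p(\lambda)\Pi_w(\lambda)\|\le w,\qquad\|(1-\Pi_w(\lambda))\xi\|\le w^{-1}\|p(\lambda)\xi\|\quad(\xi\in Y).\tag{4}$$

**Lemma 4.** *Let $N\ge2$ and $N^{-1}\le\eta\le w\le N$. Set*

$$\Lambda_\eta=\tfrac\eta N\mathbb Z\cap[\tfrac12\omega_-N,\,3\omega_+N],\qquad\Theta_\pm=\sum_{\lambda\in\Lambda_\eta}\Pi_w(\pm\lambda).$$

*Then, with $C$ depending only on $A,I,C_0$,*

$$\|\Theta_\pm\|\le C\frac w\eta\log N,\qquad\operatorname{Tr}\Theta_\pm\le CN^2\frac w\eta\log N.$$

*Proof.* The two signs are treated in the same way, so consider $\Theta_+$. Let $\xi,\xi'$ be unit vectors in the ranges of $\Pi_w(\lambda)$ and $\Pi_w(\lambda')$. The imaginary and real parts of $\langle p(\lambda)\xi,\xi\rangle$ give

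$$\langle B\xi,\xi\rangle\le w/\lambda,\qquad\langle A\xi,\xi\rangle\le C'N^2.\tag{5}$$

Thus $|\langle B\xi,\xi'\rangle|\le w/\sqrt{\lambda\lambda'}$. The identity

$$\langle p(\lambda)\xi,\xi'\rangle-\langle\xi,p(\lambda')\xi'\rangle=(\lambda'^2-\lambda^2)\langle\xi,\xi'\rangle+i(\lambda+\lambda')\langle B\xi,\xi'\rangle$$

now yields

$$\|\Pi_w(\lambda)\Pi_w(\lambda')\|\le\frac{Cw}{N|\lambda-\lambda'|}\qquad(\lambda\ne\lambda').$$

Write $\Theta_+=K^*K$, where $K\xi=(\Pi_w(\lambda)\xi)_{\lambda\in\Lambda_\eta}$. The blocks of $KK^*$ are $\Pi_w(\lambda)\Pi_w(\lambda')$. Schur's test gives

$$\|\Theta_+\|\le1+C\sum_{1\le n\le CN^3}\frac{w}{\eta n}\le C\frac w\eta\log N.$$

Let $E$ be the spectral projection of $A$ onto $[0,2C'N^2]$. By (5), $\|E\xi\|^2\ge1/2$ for every $\xi$ as above. Hence

$$\operatorname{Tr}\Theta_+\le2\operatorname{Tr}(E\Theta_+)\le2\|\Theta_+\|\operatorname{rank}E.$$

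Finally, $\operatorname{rank}E\le CN^2$ by (H). ∎

## 3. The main linear estimate

**Proposition 5.** *Let $G\subset I$ be any set. Let $V(\omega)$, $\omega\in G$, be real functions on $\mathbb T\times X$ with*

$$|V(\omega)|_2\le C_0,\qquad|V(\omega)-V(\omega')|_0\le C_0|\omega-\omega'|.$$

*Put $L=\omega^2\partial_t^2+\omega B\partial_t+A+V(\omega)$. For every $N\ge N_*(A,B,I,C_0)$ there is a Borel set $\mathcal B$ with $|\mathcal B|\le N^{-1/200}$ such that*

$$\|(1-P_{2N})v\|\le N^{21}\Big(\|(P_{N'}-P_N)Lv\|+C_l\big(1+|V(\omega)|_l\big)N^{-l/100}\|v\|\Big)\tag{6}$$

*for all $\omega\in G\setminus\mathcal B$, $N'\in[2N,N^2]$, $v\in\mathcal P_{N'}$ and $l\ge2$.*

Neither $V$ nor $B$ is assumed small, and $\mathcal B$ does not depend on $l$.

*Proof.* Throughout, $N$ is large.

**Step 1. A polynomial bound.** Let $J\subset(N,N^2]$ be an interval of integers. On the range of $P_J$, consider the self-adjoint operator

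$$H_J(\omega)=P_J\big(\omega^2\partial_t^2+A+V(\omega)\big)P_J,$$

with eigenvalues $E_1(\omega)\le E_2(\omega)\le\cdots$. For $\omega<\omega'$ in $G$,

$$H_J(\omega')-H_J(\omega)\le-(2\omega_-N^2-C_0)(\omega'-\omega)\le-\omega_-N^2(\omega'-\omega).$$

By the min–max principle, each set $\{\omega\in G:|E_i(\omega)|<N^{-9}\}$ lies in an interval of length $CN^{-11}$. Since $H_J\ge A-CN^4$ and $\#J\le N^2$, hypothesis (H) shows that this set is empty for $i>CN^6$. There are at most $N^4$ choices of $J$.

Remove all these intervals, whose total length is at most $C/N$. For the remaining $\omega\in G$, Lemma 3 with $\Gamma=\operatorname{diag}(\omega kB)_{k\in J}$ gives

$$\|(P_JLP_J)^{-1}\|\le CN^{20}\qquad\text{for every such }J.\tag{7}$$

**Step 2. Finding a good window.** Put $b=\lceil N^{1/100}\rceil$. Divide $I$ into $\lceil N^{1/2}\rceil$ equal intervals. In each interval $I_*$ that meets $G$, choose $\omega_*\in G\cap I_*$ and put $U=V(\omega_*)$. Then

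$$|V(\omega)-U|_0\le CN^{-1/2}\qquad(\omega\in G\cap I_*).\tag{8}$$

Fix $I_*$. Let $U_n$ be the Fourier coefficients of $U$, and define $p(\lambda)$ using the mean $U_0$. Write $\Pi=\Pi_{b^8}$ and $[\lambda]=\lfloor N\lambda\rfloor/N$. For $|\lambda|,|\lambda'|\le3\omega_+N$,

$$\|p(\lambda)-p(\lambda')\|\le CN|\lambda-\lambda'|.\tag{9}$$

Call an integer $k\in(N,2N]$ *bad* for $\omega\in I_*$ if at least one of the following holds:

- **(i)** $\|p(\omega k)\xi\|<b^{-3}\|\xi\|$ for some $\xi\in Y$;
- **(ii)** for some integer $k'\in(N,2N]$ with $0<|k-k'|\le b$,
$$\big\|\Pi(-[\omega k])\,U_{k-k'}\,\Pi([\omega k'])\big\|_{\rm HS}>b^{-8}.$$

Here HS denotes the Hilbert–Schmidt norm. Both conditions define Borel sets of $\omega$.

*Counting (i).* Let $\mathcal S$ be the set of $\lambda\in[\omega_-N,2\omega_+N]$ such that $\|p(\lambda)\xi\|<b^{-3}\|\xi\|$ for some $\xi$. Take $\eta=b^{-3}$. By (4) and (9), each point of $\mathcal S$ lies within $\eta/N$ of a point of $\Lambda_\eta$ at which $\Pi_{C\eta}\ne0$. By the trace bound of Lemma 4, there are at most $CN^2\log N$ such points. Hence

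$$|\mathcal S|\le CNb^{-3}\log N.$$

For a given $\lambda\in\mathcal S$, at most $CN|I_*|$ integers $k$ satisfy $\lambda/k\in I_*$. The substitution $\lambda=\omega k$ therefore gives

$$\int_{I_*}\#\{k:\text{(i) holds}\}\,d\omega=\int_{\mathcal S}\sum_{N<k\le2N}\frac{\mathbf 1_{I_*}(\lambda/k)}k\,d\lambda\le C|I_*|Nb^{-3}\log N.\tag{10}$$

*Counting (ii).* Fix $n\ne0$ and $\lambda,\lambda'\in\Lambda_1$. Consider the pairs $(\omega,k)$ with $\omega\in I$, $k\in(N,2N]$ and

$$[\omega k]=\lambda,\qquad[\omega(k-n)]=\lambda'.$$

Each such pair satisfies $|\omega n-(\lambda-\lambda')|\le1/N$. So any two of them satisfy $|\omega_1-\omega_2|\le2/N$, and

$$\omega_1|k_1-k_2|\le|\omega_1k_1-\omega_2k_2|+k_2|\omega_1-\omega_2|\le5.$$

Thus at most $C$ values of $k$ occur. For each of them, $\omega$ lies in an interval of length at most $N^{-2}$.

Sum over those $k$ for which both $k$ and $k-n$ lie in $(N,2N]$, and use Lemma 4 with $\eta=1$ and $w=b^8$:

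$$\begin{aligned}
\int_I\sum_k\big\|\Pi(-[\omega k])U_n\Pi([\omega(k-n)])\big\|_{\rm HS}^2\,d\omega
&\le CN^{-2}\sum_{\lambda,\lambda'\in\Lambda_1}\|\Pi(-\lambda)U_n\Pi(\lambda')\|_{\rm HS}^2\\
&=CN^{-2}\operatorname{Tr}(U_n^*\Theta_-U_n\Theta_+)\\
&\le CN^{-2}\|\Theta_-\|\operatorname{Tr}\Theta_+\\
&\le Cb^{16}\log^2N.
\end{aligned}$$

Chebyshev's inequality and summation over $0<|n|\le b$ give

$$\int_{I_*}\#\{k:\text{(ii) holds}\}\,d\omega\le Cb^{33}\log^2N.$$

This is smaller than the right-hand side of (10), because $N|I_*|\asymp b^{50}$.

The interval $(N,2N]$ contains at least $N/(4b^2)$ disjoint windows of $2b^2+1$ consecutive integers. By Markov's inequality, the set of $\omega\in I_*$ for which each of these windows contains a bad integer has measure at most $C|I_*|b^{-1}\log N$.

Let $\mathcal B$ be the union of these sets over all $I_*$, together with the intervals removed in Step 1. Then

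$$|\mathcal B|\le Cb^{-1}\log N+C/N\le N^{-1/200}.$$

From now on fix $\omega\in G\setminus\mathcal B$, write $V=V(\omega)$, and choose a window

$$W=\{k\in\mathbb Z:|k-M|\le b^2\}\subset(N,2N]$$

that contains no bad integer.

**Step 3. Decay inside the window.** For $k\in W$ let $R_k=p(\omega k)^{-1}$. Since (i) fails, $\|R_k\|\le b^3$. By (4) and (9),

$$\|(1-\Pi([\omega k]))R_k\|\le b^{-8}\|p([\omega k])R_k\|\le Cb^{-5}.$$

The same argument applied to $R_k^*=p(-\omega k)^{-1}$ gives

$$\|R_k(1-\Pi(-[\omega k]))\|\le Cb^{-5}.$$

Insert these projections on the two sides of $U_{k-k'}$. Since (ii) fails, we obtain

$$\|R_kU_{k-k'}R_{k'}\|\le b^6b^{-8}+Cb^3b^{-5}\le Cb^{-2}\qquad(k,k'\in W,\ 0<|k-k'|\le b).\tag{11}$$

Let $V^\flat$ and $U^\flat$ be the functions $P_bV$ and $P_bU$, acting by multiplication. On the range of $P_W$, put

$$R=\operatorname{diag}(R_k),\qquad Z=P_W(V^\flat-U_0)P_W.$$

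Then $\|Z\|\le C$, and $Z$ changes time frequencies by at most $b$. Split $V^\flat-U_0=(U^\flat-U_0)+(V^\flat-U^\flat)$. The first term has $2b$ diagonals, each controlled by (11). The second has norm at most $CbN^{-1/2}$ by (8). Hence

$$\|RZR\|\le Cb^{-1}+Cb^7N^{-1/2}\le Cb^{-1}.$$

It follows that $\|(RZ)^2\|\le1/4$, and that $\|(RZ)^iR\|\le2^{-i}b^3$ for all $i\ge0$.

For $v\in\mathcal P_{N'}$ we have $(R^{-1}+Z)P_Wv=f_1+f_2$, where

$$f_1=P_WLv-P_W(V-V^\flat)v,\qquad f_2=-P_WV^\flat(1-P_W)v.$$

Therefore

$$P_Wv=\sum_{i\ge0}(-RZ)^iR(f_1+f_2).$$

The frequencies of $f_2$ satisfy $|k-M|>b^2-b$. So for $i\le b-2$, the term $(RZ)^iRf_2$ has no frequency in the core $W_0=\{k:|k-M|\le b\}$. Using (3) for $f_1$, we obtain

$$\|P_{W_0}v\|\le Cb^3\big(\|P_WLv\|+\theta\|v\|\big),\qquad\theta=|V|_l\,b^{1-l}+2^{-b}.\tag{12}$$

**Step 4. Beyond the window.** Let $J=(M,N']\cap\mathbb Z$. Then

$$P_JLP_Jv=P_JLv-P_JV^\flat(1-P_J)v-P_J(V-V^\flat)(1-P_J)v.$$

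All frequencies of $(1-P_J)v$ are at most $M$. Hence the middle term on the right involves only $P_{W_0}v$. By (3), (7) and (12),

$$\|P_Jv\|\le CN^{20}b^3\big(\|(P_{N'}-P_N)Lv\|+\theta\|v\|\big).$$

Since $L$ commutes with complex conjugation, applying this to $\bar v$ gives the same bound for $P_{-J}v$. Now (6) follows from $M\le2N$, $Cb^4\le N$ and $2^{-b}\le C_lb^{-l}$. ∎

## 4. The Newton scheme

We treat both theorems at once. For real $z$ define

$$\mathcal F_\omega(z)=\big(\omega^2\partial_t^2+\omega B\partial_t+A+q(\omega)+\Phi\big)z+\mathcal N(z),$$

$$\mathcal N(z)=\nu(z)(z-\Phi z)-F(t,x,z-\Phi z),$$

in one of two cases.

- **Case I.** Here $\mu_1>0$, and $q$, $\Phi$ and $\nu$ are zero.
- **Case II.** Here $B=0$, and $\mu,\phi$ are as in Theorem 2. We take $q(\omega)=\omega^2-\mu$ and $\nu(z)=2\langle z,\phi\cos t\rangle$. The operator $\Phi$ is the orthogonal projection onto the span of $\phi\cos t$ and $\phi\sin t$.

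Fix the following constants, which we do not try to optimize:

$$\chi=1.001,\quad\tau=22000,\quad s=10^7,\quad S=3003s,\quad r=S+2,\quad\kappa=\frac1{500s}.$$

They satisfy

$$\chi\tau=\tau+22,\qquad\tau+21-\frac s{100}\le-\frac s{200},\qquad S(1-\chi^{-1})=3s.\tag{13}$$

**Proposition 6.** *In either case, let $[F]_r\le\varepsilon$ with $\varepsilon$ sufficiently small. There are a Borel set $G\subset I$ with $|I\setminus G|\le\varepsilon^\kappa$ and real solutions $z(\omega)$ of $\mathcal F_\omega(z)=0$, $\omega\in G$, such that*

$$\|z(\omega)\|_2\le\varepsilon^{3/4},\qquad\|z(\omega)-z(\omega')\|_0\le|\omega-\omega'|.$$

*If $[F]_l<\infty$ for all $l$, then $z(\omega)\in C^\infty(\mathbb T;Y)$.*

The proof occupies the rest of this section. Until §4.5, constants are independent of $F$, $\varepsilon$, $\omega$ and the step of the iteration.

### 4.1. Estimates on the nonlinearity

The derivative of $\mathcal N$ is $d\mathcal N(z)h=\Psi(z)h+Q(z)h$, where

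$$\Psi(z)=\nu(z)-\partial_yF(t,x,z-\Phi z),\qquad Q(z)h=\nu(h)(z-\Phi z)-\Psi(z)\Phi h.$$

The function $\Psi(z)$ is real, and $Q(z)=Q(z)P_1$. We extend $d\mathcal N(z)$ to a complex-linear operator on $L^2$.

Let $z,z'$ lie in a small fixed ball for $|\cdot|_0$. We use the standard Moser composition estimate in $t$, for each fixed $x$. It follows from the chain rule and the inequality $|z|_i\le C|z|_0^{1-i/l}|z|_l^{i/l}$. For $l\le r-2$ it gives

$$|\mathcal N(z)|_l+|\Psi(z)|_l\le C_l(1+|z|_l),\qquad|Q(z)h|_l\le C_l(1+|z|_l)\|h\|.\tag{14}$$

Directly from the formulas,

$$\|d\mathcal N(z)-d\mathcal N(z')\|\le C|z-z'|_0,\qquad\|\mathcal N(0)\|+\|d\mathcal N(0)\|\le C_1\varepsilon.\tag{15}$$

Put $\mathcal R(z,h)=\mathcal N(z+h)-\mathcal N(z)-d\mathcal N(z)h$. For small $h,h'$, integrating (15) along segments gives

$$\begin{aligned}
\|\mathcal R(z,h)\|&\le C|h|_0^2,\\
\|\mathcal R(z,h)-\mathcal R(z',h')\|&\le C(|h|_0+|h'|_0)(|z-z'|_0+|h-h'|_0).
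\end{aligned}\tag{16}$$

### 4.2. The induction hypotheses

Put $N_0=(C_1\varepsilon)^{-1/(2s)}$ and $N_j=N_0^{\chi^j}$ for $j\ge-1$. For a quantity depending on $\omega$, write

$$\delta f=\frac{f(\omega)-f(\omega')}{\omega-\omega'}.$$

Bounds on $\delta f$ refer to all pairs $\omega\ne\omega'$ in the current parameter set.

We construct Borel sets $I\supset G_0\supset G_1\supset\cdots$ and real functions $z_j(\omega)$, $\omega\in G_j$. Writing $e_j=\mathcal F_\omega(z_j)$ and $T_j=d\mathcal F_\omega(z_j)$, we require on $G_j$:

- **(a)** $z_j=\sum_{0\le i<j}h_i$, where $h_i\in\mathcal P_{3N_i}$ and $\|h_i\|_s+\|\delta h_i\|_0\le N_i^{-1}$;
- **(b)** $\|e_j\|\le N_j^{-2s}$ and $\|\delta e_j\|\le N_j^{-s}$;
- **(c)** $\|v\|\le N_j^\tau\|P_{3N_j}T_jv\|$ for all $v\in\mathcal P_{3N_j}$.

Start with $z_0=0$. Then (a) is empty, and (b) holds by (15), since $e_0=\mathcal N(0)$ does not depend on $\omega$.

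For (c), note that $T_0-d\mathcal N(0)$ is diagonal in $k$. In Case I its block $k=0$ is $A$. In Case II its blocks $k=\pm1$ equal $A-\mu+\langle\cdot,\phi\rangle\phi$. These blocks are invertible and independent of $\omega$.

In every other block, the self-adjoint part has eigenvalues $\mu_i+q(\omega)-\omega^2k^2$. They are monotone in $\omega$, with derivative at least $2\omega_-$ in absolute value. For $|k|\le3N_0$, at most $CN_0^3$ of them ever enter $[-1,1]$.

Let $G_0$ be the set on which all of them have absolute value at least $N_0^{-4}$. Then $|I\setminus G_0|\le C/N_0$. On $G_0$, Lemma 3 bounds the inverses of these blocks by $CN_0^9$. Since $\|d\mathcal N(0)\|\le N_0^{-2s}$, property (c) follows.

### 4.3. The induction step

Assume (a)–(c) at step $j$. Write $N=N_j$, $T=T_j$ and $Q=Q(z_j)$. By (a),

$$\|z_j\|_s+\|\delta z_j\|_0\le C/N_0.$$

By (14) and (15), the potential $V=q(\omega)+\Psi(z_j)$ satisfies the hypotheses of Proposition 5 on $G_j$, with $C_0$ independent of $j$. Moreover $|V|_s\le C$. Let $\mathcal B$ be the exceptional set given by that proposition, and put $G_{j+1}=G_j\setminus\mathcal B$. We now work on $G_{j+1}$.

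**Linear estimates.** We have $T=L+\Phi+Q$, with $(1-P_N)\Phi=0$ and $\|(1-P_N)Q\|\le CN^{-s}$. So for $2N\le N'\le N^2$ and $v\in\mathcal P_{N'}$, estimate (6) gives

$$\|(1-P_{2N})v\|\le CN^{21}\big(\|(P_{N'}-P_N)Tv\|+N^{-s/100}\|v\|\big).\tag{17}$$

Now let $v\in\mathcal P_{3N}$. Then

$$(1-P_{3N})Tv=(1-P_{3N})\big(Qv+VP_{2N}v+V(1-P_{2N})v\big).$$

The first two terms contribute at most $CN^{1-s}\|v\|$, by (14) and (3). Applying (17) to the third gives

$$\|(1-P_{3N})Tv\|\le CN^{21}\big(\|(P_{3N}-P_N)Tv\|+N^{-s/100}\|v\|\big).\tag{18}$$

Also $\|Av\|\le\|P_{3N}Tv\|+CN^2\|v\|$. Together with (c), and summing over the Fourier modes, this gives

$$\|v\|_l\le C_lN^{l+\tau+3}\|P_{3N}Tv\|.\tag{19}$$

Finally, $\|(\delta T)v\|\le CN^2\|v\|$.

**The correction, and (a).** By (c) there is a unique $h=h_j\in\mathcal P_{3N}$ with

$$P_{3N}Th=-P_Ne_j.\tag{20}$$

It is real by uniqueness. By (b), (c) and (19),

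$$\|h\|\le N^{\tau-2s},\qquad\|h\|_l\le C_lN^{l+\tau+3-2s}.\tag{21}$$

Taking differences in (20) gives

$$P_{3N}T(\omega)\delta h=-P_N\delta e_j-P_{3N}(\delta T)h(\omega'),\qquad\|(\delta T)h(\omega')\|\le CN^{\tau+2-2s}.\tag{22}$$

Hence $\|\delta h\|\le CN^{\tau-s}$ and $\|\delta h\|_0\le CN^{\tau+3-s}$. So $z_{j+1}=z_j+h$ satisfies (a).

**The new error, and (b).** The degree of $z_j$ is at most $3N_{j-1}\le N$. Therefore $(1-P_N)e_j=(1-P_N)\mathcal N(z_j)$, and (20) gives

$$e_{j+1}=(1-P_N)\mathcal N(z_j)+(1-P_{3N})Th+\mathcal R(z_j,h).\tag{23}$$

*First term.* Bernstein's inequality gives $|z_j|_l+|\delta z_j|_l\le C_lN_{j-1}^l$. The quantity $\delta[\mathcal N(z_j)]$ is the average of $d\mathcal N(z)\delta z_j$ over the segment joining $z_j(\omega')$ to $z_j(\omega)$. Thus (14) and Leibniz's rule give

$$|\mathcal N(z_j)|_S+|\delta[\mathcal N(z_j)]|_S\le CN_{j-1}^S.$$

So the first term of (23) and its difference quotient have norm at most $C(N_{j-1}/N)^S=CN^{-3s}$.

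*Second term.* By (20), $(P_{3N}-P_N)Th=0$. Hence (18), (21) and (13) give

$$\|(1-P_{3N})Th\|\le CN^{21-s/100+\tau-2s}\le CN^{-2s-s/200}.$$

The difference quotient of this term is $(1-P_{3N})\big(T(\omega)\delta h+(\delta T)h(\omega')\big)$. By (18) and (22), its norm is at most

$$CN^{21}\big(N^{\tau+2-2s}+N^{-s/100+\tau-s}\big)\le CN^{-s-s/200}.$$

*Third term.* By (16) and (21), its norm is at most $CN^{2\tau+6-4s}$. Its difference quotient has norm at most $CN^{\tau+3-2s}$.

Altogether,

$$\|e_{j+1}\|\le CN^{-2s-s/200},\qquad\|\delta e_{j+1}\|\le CN^{-s-s/200}.\tag{24}$$

Since $N_{j+1}^{-2s}=N^{-2s-s/500}$ and $N_{j+1}^{-s}=N^{-s-s/1000}$, property (b) follows when $N_0$ is large.

**The next inverse, and (c).** Let $N'=3N_{j+1}\le N^2$. Take $v\in\mathcal P_{N'}$ and put $f=P_{N'}Tv$. Because $Q=QP_1$,

$$P_{3N}TP_{3N}v=P_{3N}f-P_{3N}V(1-P_{3N})v.$$

By (c) and (17),

$$\|v\|\le CN^\tau\big(\|f\|+\|(1-P_{2N})v\|\big)\le CN^{\tau+21}\big(\|f\|+N^{-s/100}\|v\|\big).$$

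By (15) and (21), $\|T_{j+1}-T\|\le CN^{\tau+3-2s}$. So we may replace $f$ by $P_{N'}T_{j+1}v$, and absorb all terms containing $\|v\|$ using (13). This gives

$$\|v\|\le CN^{\tau+21}\|P_{N'}T_{j+1}v\|.$$

Since $CN^{\tau+21}\le N^{\tau+22}=N_{j+1}^\tau$, property (c) holds at step $j+1$. The induction is complete.

### 4.4. Convergence

Let $G=\bigcap_jG_j$. Then

$$|I\setminus G|\le C/N_0+\sum_{j\ge0}N_j^{-1/200}\le CN_0^{-1/200}\le\varepsilon^\kappa.$$

On $G$, property (a) shows that $z_j$ converges in $C^s(\mathbb T;Y)$ to some $z$, with $\|\delta z\|_0\le1$. By (b), $\mathcal F_\omega(z)=0$. By (21),

$$\|z\|_2\le CN_0^{\tau+5-2s}\le\varepsilon^{3/4}.$$

### 4.5. Smoothness

Suppose $[F]_l<\infty$ for all $l$, so that (14) holds for all $l$. Fix $\omega\in G$. Assume that $\|e_j\|=O(N_j^{-2\sigma})$ as $j\to\infty$, for some integer $\sigma\ge s$. This is true for $\sigma=s$.

By (19) and (20), $\|z_j\|_\sigma$ is bounded. The exceptional set in Proposition 5 does not depend on $l$. Therefore (17) and (18) hold with $\sigma$ in place of $s$, with constants independent of $j$.

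Estimate the three terms of (23) again, with $\sigma$ in place of $s$ and $3003\sigma$ in place of $S$. The result is

$$\|e_{j+1}\|=O\big(N_j^{-2\sigma-\sigma/200}\big)=O\big(N_{j+1}^{-2(\sigma+1)}\big).$$

By induction the assumption holds for every $\sigma\ge s$. Then (19) shows that $\sum h_j$ converges in every $C^l(\mathbb T;Y)$. This proves Proposition 6. ∎

## 5. Proofs of the theorems

**Proof of Theorem 1.** This is Case I of Proposition 6. ∎

**Proof of Theorem 2.** Fix a compact interval $K\subset(0,\infty)$ of masses. Choose $I$ so that $K$ lies in the interior of $\{\omega^2-\mu:\omega\in I\}$. For small $\varepsilon$, put

$$F(t,x,y)=\varepsilon^{-1}g\big(x,\varepsilon(\phi(x)\cos t+y)\big).$$

Since $\phi\in L^\infty$ and $g$ vanishes to second order, $[F]_r\le C\varepsilon$. Case II of Proposition 6 gives a set $G$ with $|I\setminus G|\le C\varepsilon^\kappa$, and smooth solutions $z(\omega)$ with $\|z\|_2\le C\varepsilon^{3/4}$.

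*The equation.* Write $\Phi z=\nu(z)\phi\cos t+\beta\phi\sin t$, and set

$$v=\phi\cos t+z-\Phi z,\qquad m(\omega)=\omega^2-\mu+\nu(z(\omega)).$$

The operator $\omega^2\partial_t^2+A+\omega^2-\mu$ vanishes on the range of $\Phi$. So $\mathcal F_\omega(z)=0$ reads

$$\omega^2v_{tt}+Av+m(\omega)v-\varepsilon^{-1}g(x,\varepsilon v)+\beta\phi\sin t=0.$$

Take the scalar product with $v_t$. The first four terms give integrals of time derivatives, which vanish. Since $\Phi v_t=-\phi\sin t$, the last term gives $-\beta/2$. Hence $\beta=0$.

Thus $u=\varepsilon v(\omega t)$ solves (2) with mass $m(\omega)$. It satisfies the bound in the theorem when $\varepsilon$ is small.

*The masses attained.* Extend $\omega\mapsto\nu(z(\omega))$ from $G$ to $I$, keeping its Lipschitz constant and its bound $C\varepsilon^{3/4}$. The resulting function $m$ is Lipschitz uniformly in $\varepsilon$, and $m(I)\supset K$ for small $\varepsilon$. Therefore $K\setminus m(G)$ is contained in $m(I\setminus G)$, which has measure at most $C\varepsilon^\kappa$.

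*Fixing the mass.* Let $\Sigma$ be the set of $(\varepsilon,m)\in(0,1)\times K$ for which a solution as in the theorem exists. It is the projection of a closed subset of the Polish space $(0,1)\times K\times(0,\infty)\times C^\infty(\mathbb T;Y)$. So it is analytic, and hence Lebesgue measurable. Put

$$d_n(m)=2^n\big|\{\varepsilon\in(0,2^{-n}):(\varepsilon,m)\notin\Sigma\}\big|.$$

By Fubini's theorem, $\int_Kd_n\le C2^{-n\kappa}$ for large $n$. Hence $\sum_nd_n(m)<\infty$, and so $d_n(m)\to0$, for almost every $m\in K$. For these $m$, the set $\mathcal E_m=\{\varepsilon:(\varepsilon,m)\in\Sigma\}$ has density one at $0$. Exhausting $(0,\infty)$ by countably many intervals $K$ completes the proof. ∎

## 6. Frequencies must be excluded

The set $G$ in Theorem 1 can be forced to be meagre, even for a linear equation with nonzero damping. The mechanism is that of the resonance examples in [12, 13]. We give a version in which one forcing profile works for all the exceptional frequencies.

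**Proposition 7.** *On $\mathbb S^2$, let $A=1-\Delta$, and let $0\le a\in L^\infty$ vanish near the equator. There are $f\in C^\infty(\mathbb T\times\mathbb S^2)$ and a dense $G_\delta$ set of $\omega>0$ for which*

$$\omega^2z_{tt}+\omega az_t+Az=\varepsilon f$$

*has no weak solution $z\in L^2(\mathbb T\times\mathbb S^2)$ for any $\varepsilon\ne0$.*

*Proof.* Let $\phi_j$ be the $L^2$-normalization of the spherical harmonic $\operatorname{Re}(x_1+ix_2)^j$. Then $A\phi_j=\lambda_j^2\phi_j$ with $\lambda_j^2=j^2+j+1$. The normalizing factor grows polynomially, and $|x_1+ix_2|$ is bounded away from $1$ on the support of $a$. Hence $\|a\phi_j\|\le Ce^{-cj}$ for some $c>0$. Put

$$f=\sum_{j,k\ge1}e^{-\sqrt j-\sqrt k}\,\phi_j\cos kt.$$

If $z$ is a solution, testing against $\phi_j\cos kt$ gives

$$\tfrac12|\varepsilon|e^{-\sqrt j-\sqrt k}\le\|z\|\big(|\lambda_j^2-\omega^2k^2|+C\omega ke^{-cj}\big).\tag{25}$$

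The set

$$\bigcap_{n\ge1}\ \bigcup_{j\ge n,\ k\ge1}\{\omega>0:|\omega k-\lambda_j|<e^{-j}\}$$

is a dense $G_\delta$, because the numbers $\lambda_j/k$ with $j\ge n$ are dense for every $n$. For $\omega$ in this set, there are arbitrarily large $j$ and $k\asymp j$ for which the right-hand side of (25) is exponentially small in $j$. This contradicts (25). ∎
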